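\documentclass[12pt,a4paper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{problem*}{Problem}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\HH}{\mathbf{H}^2}
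\newcommand{\OO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}

\title{Simple amalgams of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Pi_g$ be the fundamental group of the closed orientable surface of genus $g$. We show that, for all $g_1,g_2\geq 2$, the groups $\Pi_{g_1}$ and $\Pi_{g_2}$ can be amalgamated along subgroups of finite index so that the resulting group is simple. This settles the analogue for closed surfaces of a problem of P.~M.~Neumann on free groups. The simple groups obtained are finitely presented, have cohomological dimension three, and act on the circle in such a way that no non-trivial element fixes an arc pointwise. Among torsion-free cocompact lattices in simple Lie groups, the surface groups are the only ones that can be amalgamated in this way.
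\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with a two-dimensional version of the next problem, which was raised by Peter Neumann in \cite{Neumann}.

\begin{problem*}[Neumann, 1973]
Is there a simple group $A_1\ast_C A_2$ in which $A_1$ and $A_2$ are finitely generated free groups and $C$ has finite index in both?
\end{problem*}

Bhattacharjee \cite{Bhattacharjee} found such an amalgam with no non-trivial finite quotient, and Burger and Mozes \cite{BM2} then solved the problem by constructing simple lattices in products of two trees. Smaller examples were given by Rattaggi \cite{Rattaggi} and by Radu \cite{Radu}, who obtained a simple group $F_3\ast_{F_{11}}F_3$. More recently, Amir and Lazarovich \cite{AL} constructed simple lattices in products of Davis complexes. Two other recent constructions take place in the abstract commensurator of a free group. Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel \cite{BELRVW} found new finitely generated simple subgroups there, and Ji, Xie and Yang \cite{JXY} obtained a finitely presented simple group of cohomological dimension three by amalgamating two lattices along a free group.

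Topologically, an amalgam as in Neumann's problem is given by two finite graphs and a common finite cover. It is natural to replace the graphs by closed surfaces. By a \textbf{surface group} we mean the fundamental group $\Pi_g$ of a closed orientable surface of genus $g\geq 2$.

\begin{question*}
Is there a simple group $A_1\ast_C A_2$ in which $A_1$ and $A_2$ are surface groups and $C$ has finite index in both?
\end{question*}

To our knowledge this question was open, although we do not know of a place where it is posed in print. It cannot be answered by a lattice in the product of the hyperbolic plane $\HH$ with a tree. Indeed, if the two coverings are local isometries for some hyperbolic metrics, then the amalgam acts on $\HH$. It thus has an infinite linear quotient, and by Malcev's theorem it has non-trivial finite quotients.

We prove that the answer is nevertheless positive, for all genera.

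\begin{maintheorem}\label{main:simple}
For all $g_1,g_2\geq 2$, there exist infinitely many pairwise non-isomorphic simple groups $\Pi_{g_1}\ast_C\Pi_{g_2}$ with $C$ of finite index in both factors.
\end{maintheorem}

These groups act on the circle. In contrast with Thompson's group $T$, they contain no element of small support.

\begin{maincorollary}\label{main:circle}
For each $g\geq 2$, the action of $\Pi_g$ on $\partial\HH$ extends to a faithful action of a finitely presented simple group $\Gamma$ such that:
\begin{enumerate}[(i)]
\item $\Gamma$ commensurates $\Pi_g$;
\item $\Gamma$ has a finite classifying space and cohomological dimension $3$;
\item no non-trivial element of $\Gamma$ fixes an arc pointwise.
\end{enumerate}
\end{maincorollary}

Together with Mostow rigidity, Theorem~\ref{main:simple} also decides Neumann's problem for all torsion-free cocompact lattices in simple Lie groups.

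\begin{maincorollary}\label{main:lattices}
Let $\Lambda$ be a torsion-free cocompact lattice in a connected non-compact simple Lie group $G$ with trivial center. There is a simple amalgam of two copies of $\Lambda$ over a subgroup of finite index if and only if $G\cong\PSL_2(\RR)$.
\end{maincorollary}

The construction begins with an arithmetic lattice $S$ in $\SL_2(\RR)\times\SL_2(\QQ_5)$. It is an amalgam $S_1\ast_C S_2$ of two surface groups of large genus. We forget the hyperbolic structure of $S_i$ and embed this group with finite index in $A_i=\Pi_{g_i}$, which gives
$$\Gamma=A_1\ast_{S_1}S\ast_{S_2}A_2=A_1\ast_C A_2.$$
In \S\ref{section:flowers} we describe two tuples of elements of $A_i$ whose images can only be conjugate, in a quotient where $A_i$ becomes finite, if $A_i$ becomes trivial. We also put these tuples in a standard position in a finite cover. In \S\ref{section:arithmetic} we find two tuples of $S_i$ that are in the same standard position and are conjugate in $S$. The embedding of $S_i$ in $A_i$ is chosen to match the two pairs.

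To conclude with Margulis' Normal Subgroup Theorem for $S$, we need every non-trivial normal subgroup of $\Gamma$ to meet $S$. By an observation that we take from Caprace \cite[Appendix~A]{Radu}, this holds as soon as the finite index subgroups of $C$ have trivial centralizers in $\Gamma$. We establish the latter property in \S\ref{section:centralizers}, following the strategy of Ji, Xie and Yang \cite{JXY}. The three statements above are proved in \S\ref{section:simple}.

\section{Flowers in finite covers of a surface}\label{section:flowers}

We view a surface group as a torsion-free cocompact lattice in $\PSL_2(\RR)$, and we orient all quotients of $\HH$ by a fixed orientation of $\HH$. Two tuples of elements of a group are called \textbf{conjugate} if a single element conjugates the first to the second, entry by entry.

\subsection{Flowers and standard pairs}

\begin{definition}
A \textbf{flower} with $r$ petals in an oriented surface $\Sigma$ is a piecewise smoothly embedded wedge of $r$ numbered and oriented circles with the following property. Turning counterclockwise around the vertex, one meets the end of the first petal, the start of the first petal, the end of the second petal, the start of the second petal, and so on. The petals define an $r$-tuple in $\pi_1(\Sigma)$ up to conjugacy, and we say that the flower \textbf{carries} this tuple.

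If $\Sigma$ is closed, a pair $(\bx,\by)$ of $r$-tuples in $\pi_1(\Sigma)$ is \textbf{standard} if $\bx$ and $\by$ are carried by two disjoint flowers whose union has connected complement.
\end{definition}

A regular neighborhood of a flower is a sphere with $r+1$ holes. Conversely, each oriented sphere with $r+1$ holes is a regular neighborhood of a flower.

\begin{lemma}\label{lemma:unique}
Let $\Sigma$ and $\Sigma'$ be closed oriented surfaces of the same genus, and let $(\bx,\by)$ and $(\bx',\by')$ be standard pairs of $r$-tuples in $\pi_1(\Sigma)$ and $\pi_1(\Sigma')$. Then some isomorphism $\pi_1(\Sigma)\to\pi_1(\Sigma')$ sends $\bx$ to a conjugate of $\bx'$ and $\by$ to a conjugate of $\by'$.
\end{lemma}

\begin{proof}
The identification of the flowers respects the cyclic orders at the vertices. It therefore extends to an orientation-preserving homeomorphism between regular neighborhoods. The two complementary surfaces are connected, have $2r+2$ boundary circles and have the same Euler characteristic. By the classification of surfaces, our map extends to a homeomorphism $\Sigma\to\Sigma'$.
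\end{proof}

\begin{lemma}\label{lemma:homology}
Let $X$ be a non-empty finite graph embedded in a closed connected oriented surface $\Sigma$. Then $\Sigma\setminus X$ is connected if and only if $H_1(X)\to H_1(\Sigma)$ is injective.
\end{lemma}

\begin{proof}
The group $H_2(\Sigma,X)$ is free abelian on the components of $\Sigma\setminus X$, and the fundamental class of $\Sigma$ maps to their sum. It remains to use the exact sequence $H_2(\Sigma)\to H_2(\Sigma,X)\to H_1(X)\to H_1(\Sigma)$.
\end{proof}

\subsection{Planar tuples}

For the rest of this section, we fix a surface group $A$ of genus $g$.

\begin{definition}
A tuple $(z_1,\ldots,z_r)$ in $A$ is \textbf{planar} if there are pairwise disjoint closed arcs $I_1^-,I_1^+,\ldots,I_r^-,I_r^+$ of $\partial\HH$, in counterclockwise order, such that $z_j(\partial\HH\setminus I_j^-)\subseteq I_j^+$ for each $j$.
\end{definition}

Each non-trivial element of $A$ is hyperbolic, and so forms a planar $1$-tuple.

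\begin{lemma}\label{lemma:concatenation}
Given a finite list of planar tuples, one can replace each of them by a conjugate in $A$ so that their concatenation is planar.
\end{lemma}

\begin{proof}
Fix disjoint open arcs $L_1,L_2,\ldots$ in counterclockwise order. For the $k$-th tuple, let $J$ be the open arc going from its last arc to its first one. The pairs of fixed points of elements of $A$ are dense in $\partial\HH\times\partial\HH$, so some element has its repelling point in $J$ and its attracting point in $L_k$. A high power of this element maps $\partial\HH\setminus J$ into $L_k$, preserving the order. We conjugate the $k$-th tuple by that power.
\end{proof}

The next lemma combines two classical remarks. A subgroup that is conjugate to one of its proper subgroups cannot be separated from it in a finite quotient \cite{BN}. Moreover, an element that commutes with a subgroup also commutes with its profinite closure in every finite quotient \cite{LN,Wise}.

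\begin{lemma}\label{lemma:tuples}
Let $n\geq 2g+1$ and $r=3n+2$. There exist $r$-tuples $\bx$ and $\by$ in $A$ with the following properties.
\begin{enumerate}[(i)]
\item The concatenation of $\bx$ and $\by$ is planar.
\item The entries of $\by$ normally generate $A$.
\item Let $\psi\colon A\to G$ be a homomorphism with finite image into any group $G$. If $\psi(\bx)$ and $\psi(\by)$ are conjugate in $G$, then $\psi$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:concatenation} there is a planar pair $(a,b)$, say with arcs $I_a^-,I_a^+,I_b^-,I_b^+$. Put $u=b^2ab^{-2}$ and $v=bab^{-1}$. The arc $\partial\HH\setminus I_b^-$ contains $I_b^+,I_a^-,I_a^+$ in this order, and $b$ maps it into $I_b^+$. Hence
$$I_a^-,\quad I_a^+,\quad b^2I_a^-,\quad b^2I_a^+,\quad bI_a^-,\quad bI_a^+$$
are disjoint and in counterclockwise order. This shows that $(a,u,v)$ is planar, and so is $(u,v)$.

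Let $c_1=1,c_2,\ldots,c_n$ generate $A$. The attracting and repelling points $a^+$ and $a^-$ of $a$ lie in the interiors of $I_a^+$ and $I_a^-$. We have $c_j(a^+)\neq a^-$, since otherwise $c_j$ would reverse the axis of $a$ by discreteness, and would have order $2$. For $m$ large enough, each element $w_j=a^mc_ja^m$ therefore maps $\partial\HH\setminus I_a^-$ into $I_a^+$. Thus $(w_j,u,v)$ is planar.

We now apply Lemma~\ref{lemma:concatenation} to the list formed by the two rows
$$\begin{array}{llll}
(a,b), & (a,u,v), & \ldots, & (a,u,v),\\
(u,v), & (w_1,u,v), & \ldots, & (w_n,u,v).
\end{array}$$
Let $\bx$ and $\by$ be the two halves of the resulting planar tuple, so that (i) holds. Property (ii) follows from $w_jw_1^{-1}=a^mc_ja^{-m}$.

Let $\psi$ be as in (iii). The finite groups $\psi(\langle a,b\rangle)$ and $\psi(\langle u,v\rangle)$ are conjugate and the first contains the second, so they are equal. In particular $\psi(a)\in\psi(\langle u,v\rangle)$. For each $j$, some element of $G$ commutes with $\psi(u)$ and $\psi(v)$ and conjugates $\psi(a)$ to $\psi(w_j)$. It follows that $\psi(w_j)=\psi(a)$ for all $j$. Hence $\psi(w_jw_1^{-1})=1$, that is, $\psi(c_j)=1$.
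\end{proof}

\subsection{Covers with prescribed flowers}

\begin{theorem}[Scott]\label{theorem:Scott}
Let $H\leq A$ be finitely generated and let $X\subseteq H\backslash\HH$ be compact. There is a finite index subgroup $D\leq A$ which contains $H$ as a retract and such that $X$ embeds in $D\backslash\HH$.
\end{theorem}

\begin{proof}
See \cite{Scott} for a finite index subgroup giving the embedding, and for instance \cite{Wilton} for one giving the retraction. Their intersection has both properties.
\end{proof}

We need covers of every large degree, with large monodromy. We get them by inserting a long cycle in a given cover, as was done for free groups in \cite{WiltonAlt}.

\begin{proposition}\label{proposition:covers}
Let $\bx$ and $\by$ be $r$-tuples in $A$ whose concatenation is planar. For each sufficiently large $d$, there is a subgroup $D\leq A$ of index $d$ such that:
\begin{enumerate}[(i)]
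\item the permutation group induced by $A$ on $A/D$ contains $\Alt(d)$;
\item $D$ has a standard pair $(\bx',\by')$ with $\bx'$ conjugate to $\bx$ and $\by'$ conjugate to $\by$ in $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c$ be a non-separating simple closed geodesic of $\Sigma=A\backslash\HH$. Choose loops $\alpha_1,\beta_1,\ldots,\alpha_g,\beta_g$ giving the usual presentation of $A$, in such a way that $\alpha_1$ is parallel to $c$, that $\beta_1$ crosses $c$ once, and that all loops other than $\beta_1$ avoid $c$. By Lemma~\ref{lemma:concatenation}, there is a conjugate $\alpha$ of $\alpha_1$ such that $(\bx,\by,\alpha)$ is planar. Let $H$ be the group generated by this tuple.

Shrink each arc $I_j^+$ to the closure of the image of $\partial\HH\setminus I_j^-$. The geodesics spanning the $4r+2$ arcs then bound a fundamental domain for $H$, which is a Schottky group freely generated by our tuple. The sides corresponding to $\bx$, to $\by$ and to $\alpha$ form three consecutive blocks. We can thus draw three disjoint stars in the fundamental domain, one for each block, whose endpoints are matched by the generators. In $H\backslash\HH$ they become a flower carrying $\bx$, a flower carrying $\by$, and a simple closed curve representing $\alpha$. After an ambient isotopy, this curve is the closed geodesic $c'$ of $\alpha$, which maps homeomorphically onto $c$.

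Let $X$ be the union of $c'$ and the two flowers. Theorem~\ref{theorem:Scott} gives a finite cover $\Sigma'\to\Sigma$, of degree $d'$ say, in which $X$ embeds and such that $H_1(X)=H_1(H)$ injects in $H_1(\Sigma')$. By Lemma~\ref{lemma:homology}, the set $\Sigma'\setminus X$ is connected.

Fix an odd prime $q>d'$, and suppose that $k=d-d'$ is larger than $q$. Let $\Sigma''\to\Sigma$ be the connected cover with sheets $1,\ldots,k$ on which $\beta_1$ acts as $(1\ 2\ \cdots\ k)$, $\alpha_2$ acts as $(1\ 2\ \cdots\ q)$, and the other generators act trivially. Let $c''$ be the lift of $c$ that is crossed when following $\beta_1$ from sheet $k$ to sheet $1$. It is non-separating and maps homeomorphically onto $c$. We cut $\Sigma'$ along $c'$ and $\Sigma''$ along $c''$, and reglue crosswise. The result is a connected cover of $\Sigma$ of degree $d$. It contains the two flowers, and their complement is connected because $\Sigma'\setminus X$ and $\Sigma''\setminus c''$ are. Its fundamental group $D$ therefore satisfies (ii).

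In the new cover, $\alpha_2$ acts as it did on the sheets of $\Sigma'$ and of $\Sigma''$, and $\beta_1$ still sends $j$ to $j+1$ for $1\leq j<k$. As $q$ is a prime larger than $d'$, some power of $\alpha_2$ acts as the single cycle $(1\ \cdots\ q)$. The monodromy group thus contains the cycles $(j+1\ \cdots\ j+q)$ for $0\leq j\leq k-q$. Two consecutive ones differ by a $3$-cycle and generate a $2$-transitive group on $q+1$ points, which must then be the alternating group. Now recall that the alternating groups of two intersecting sets of size at least $3$ generate the alternating group of their union. We first deduce that the monodromy group contains $\Alt(\{1,\ldots,k\})$. Since it is transitive and $k>d/2$, we then deduce that it contains $\Alt(d)$.
\end{proof}

\section{Flowers in arithmetic surfaces}\label{section:arithmetic}

\subsection{The lattices \texorpdfstring{$S(N)$}{S(N)}}

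Let $\OO$ be a maximal order in the quaternion algebra over $\QQ$ ramified exactly at $2$ and $3$, and put $p=5$. We fix isomorphisms $\OO\otimes\RR\cong M_2(\RR)$ and $\OO\otimes\ZZ_p\cong M_2(\ZZ_p)$. For $N\geq 1$ coprime to $30$, let $S(N)$ be the group of elements of $\OO[1/p]$ of reduced norm $1$ that are congruent to $1$ modulo $N$. This group acts on $\HH$ and on the Bruhat--Tits tree $T$ of $\SL_2(\QQ_p)$. We write $o_1$ for the vertex of $T$ fixed by $\SL_2(\ZZ_p)$, and we choose a neighbor $o_2$ of $o_1$.

\begin{theorem}\label{theorem:arithmetic}
Let $N>1$ be coprime to $30$ and let $S=S(N)$.
\begin{enumerate}[(i)]
\item The group $S$ is a torsion-free cocompact lattice in $\SL_2(\RR)\times\SL_2(\QQ_p)$. It embeds in $\PSL_2(\RR)$ and has dense image in $\SL_2(\QQ_p)$.
\item Each non-trivial normal subgroup of $S$ has finite index.
\item Let $\Delta\leq S$ be a finitely generated non-abelian group fixing a vertex of $T$. For all but finitely many primes $q$, reduction modulo $q$ maps $\Delta$ onto $\SL_2(\FF_q)$.
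\end{enumerate}
\end{theorem}

\begin{proof}
For (i), see \cite[Chapters~III and~IV]{Vigneras}. There is no torsion because the trace of a torsion element is an integer in $[-2,2]$ that is congruent to $2$ modulo $N\geq 7$. Assertion (ii) is Margulis' Normal Subgroup Theorem \cite[Chapter~VIII, \S2]{Margulis}. In (iii), the group $\Delta$ is a non-elementary Fuchsian group and is thus Zariski dense, so the main theorem of \cite{MVW} applies.
\end{proof}

By (i), the stabilizer $S_v$ of a vertex $v$ of $T$ is a surface group, and it is dense in the stabilizer of $v$ in $\SL_2(\QQ_p)$. Hence $S_v$ is transitive on each sphere around $v$, it acts on the neighbors of $v$ as the simple group $\PSL_2(\FF_p)$, and the kernel of this last action induces a $p$-group on each ball around $v$. Writing $S_i=S_{o_i}$ and $C=S_1\cap S_2$, we also get $S=S_1\ast_C S_2$ with $[S_i:C]=p+1$; see \cite[Chapter~II, \S1.4]{Serre}.

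We will also use the following result on number fields.

\begin{theorem}[Chevalley]\label{theorem:Chevalley}
Let $E$ be a finitely generated subgroup of the multiplicative group of a number field, and let $m,b\geq 1$. There is an integer $N$ coprime to $b$ such that each element of $E$ congruent to $1$ modulo $N$ is an $m$-th power in $E$.
\end{theorem}

\begin{proof}
See \cite[Th\'eor\`eme~1]{Chevalley}.
\end{proof}

\subsection{Two conjugate flowers}

Fix $r\geq 1$. Choose hyperbolic elements $a_1,\ldots,a_r\in\OO$ of norm $1$ whose axes $\ell_1,\ldots,\ell_r$ bound half-planes with pairwise disjoint closures in $\HH\cup\partial\HH$. Take a point outside these half-planes, and let $K$ be the union of the perpendicular segments from this point to the $r$ axes. We put
$$Z=K\cup\ell_1\cup\cdots\cup\ell_r\quad\text{and}\quad\mathcal{B}=\{\gamma\in S(1)\mid\dist(o_1,\gamma o_1)\leq 6\}.$$
The set $\mathcal{B}$ is stable under inversion and contained in $p^{-3}\OO$. The use of congruences to keep geodesics apart, in the next proof, goes back to Millson \cite{Millson}.

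\begin{lemma}\label{lemma:Millson}
There is $N_0>1$ coprime to $30$ with the following property. If $\gamma\in S(N_0)\cap\mathcal{B}$ is non-trivial and $\gamma Z\cap Z\neq\varnothing$, then $\gamma$ commutes with some $a_j$, we have $\gamma Z\cap Z=\ell_j$, and $\gamma$ fixes the ball $B(o_1,4)$ of $T$ pointwise.
\end{lemma}

\begin{proof}
The form $\langle y,z\rangle=\tr(yz)$ on trace zero matrices is invariant under conjugation and has signature $(2,1)$. In the associated hyperboloid model of $\HH$, the axis $\ell_j$ is orthogonal to the positive vector $z_j=2a_j-\tr(a_j)\in\OO$. Recall that the geodesics orthogonal to two positive vectors $y$ and $z$ meet if and only if $y$ and $z$ are proportional or $\langle y,z\rangle^2<\langle y,y\rangle\langle z,z\rangle$. Their closures are disjoint if and only if $\langle y,z\rangle^2>\langle y,y\rangle\langle z,z\rangle$.

Let $\gamma\in S(N)\cap\mathcal{B}$ be non-trivial and put $z_j'=\gamma z_j\gamma^{-1}$. We have
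$$\gamma-1\in Np^{-3}\OO\quad\text{and}\quad z_j'-z_j\in Np^{-6}\OO.$$
In the three cases below, the bounds depend neither on $\gamma$ nor on $N$, and we take $N$ large.
\begin{itemize}
\item Suppose that $\gamma\ell_j$ meets $\ell_i$. Then $\langle z_i,z_j'\rangle$ is bounded and differs from $\langle z_i,z_j\rangle$ by an element of $Np^{-6}\ZZ$. So these two numbers are equal. If $i\neq j$, this is impossible because $\ell_i$ and $\ell_j$ have disjoint closures. If $i=j$, it forces $z_j'=z_j$.
\item Suppose that $\gamma\ell_j$ meets the compact set $K$. Then $z_j'$ is bounded in $M_2(\RR)$. As $\OO$ is discrete in $M_2(\RR)$, we again get $z_j'=z_j$. The same holds if $\ell_j$ meets $\gamma K$, by considering $\gamma^{-1}$.
\item Suppose that $\gamma K$ meets $K$. Then $\gamma$ is bounded in $M_2(\RR)$, so $\gamma=1$. This case does not occur.
\end{itemize}
Each point of $\gamma Z\cap Z$ thus lies on an axis $\ell_j$ such that $\gamma$ commutes with $a_j$. There is at most one such $j$, since the axes are distinct. So $\gamma Z\cap Z$ is empty or equal to $\ell_j$.

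It remains to control the action on $T$. The centralizer $E_j$ of $a_j$ in $S(1)$ is a group of $p$-units of the quadratic field $\QQ(a_j)$. It is therefore a finitely generated abelian group, and its elements that are elliptic on $T$ form a subgroup with a global fixed point. Choose $m>6$ such that the $m$-th powers of these elliptic elements fix $B(o_1,4)$ pointwise, for every $j$. The $m$-th power of an element that is hyperbolic on $T$ does not belong to $\mathcal{B}$. By Theorem~\ref{theorem:Chevalley}, we can choose a large $N_0$ coprime to $30$ such that, for every $j$, all elements of $E_j\cap S(N_0)$ are $m$-th powers in $E_j$. This integer has the required property.
\end{proof}

\begin{proposition}\label{proposition:arithmetic}
Let $r,m\geq 1$. There exist integers $N>1$ coprime to $30$ such that, for $S=S(N)$ and $i\in\{1,2\}$, the following hold.
\begin{enumerate}[(i)]
\item The Euler characteristic $\chi(S_i)$ is divisible by $2m$.
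\item The group $S_i$ has a standard pair $(\bu,\bv)$ of $r$-tuples that are conjugate in $S$.
\item The entries of $\bv$ fix all neighbors of $o_i$.
\end{enumerate}
Moreover, $|\chi(S_i)|$ can be made arbitrarily large.
\end{proposition}

\begin{proof}
Let $o=o_i$ and let $o'$ be a vertex at distance $2$ from $o$. Consider a multiple $N$ of $N_0$ that is coprime to $30$, and put $S=S(N)$ and $\Sigma_N=S_o\backslash\HH$. By density, there is $s\in S$ with $so'=o$. The sets $S_o$, $S_{o'}$ and $S_os$ are all contained in $\mathcal{B}$, and the ball $B(o_1,4)$ contains $o$, $o'$ and their neighbors.

By Lemma~\ref{lemma:Millson}, the centralizers of $a_j$ in $S_o$ and in $S_{o'}$ fix $B(o_1,4)$ pointwise. They are thus the same group. This group contains a power of $a_j$, so it is infinite cyclic, generated by some $b_j$. The same lemma shows that $Z$ has the same graph $\bar Z$ as image in $S_o\backslash\HH$ and in $S_{o'}\backslash\HH$, namely the graph obtained from $Z$ by replacing each $\ell_j$ with the circle $\langle b_j\rangle\backslash\ell_j$.

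The element $s$ induces an orientation-preserving isometry from $S_{o'}\backslash\HH$ to $\Sigma_N$. The images of $Z$ and $sZ$ in $\Sigma_N$ are therefore two embedded copies of $\bar Z$, with the same cyclic orders at the vertices. They are disjoint. Indeed, if $\gamma sZ$ met $Z$ for some $\gamma\in S_o$, then $\gamma s$ would fix $o'$ by Lemma~\ref{lemma:Millson}, whereas it sends $o'$ to $o$.

A regular neighborhood of $\bar Z$ is a sphere with $r+1$ holes. Choose a flower onto which it retracts. We obtain two disjoint flowers in $\Sigma_N$, carrying a tuple $\bu$ of elements of $\langle b_1,\ldots,b_r\rangle$ and the tuple $\bv=s\bu s^{-1}$. The entries of $\bu$ fix the neighbors of $o'$, so those of $\bv$ fix the neighbors of $o$. This gives (iii).

We still have to make the complement connected. Let $M_N\subset\Sigma_N$ be the union of the $2r$ disjoint simple closed geodesics that are the images of the lines $\ell_j$ and $s\ell_j$. It does not depend on the choice of $s$, because $s$ is unique up to left multiplication by $S_o$. Each component of $\Sigma_{N_0}\setminus M_{N_0}$ has a finitely generated non-abelian fundamental group, which embeds in $S(N_0)_o$. By Theorem~\ref{theorem:arithmetic}(iii), all these groups surject onto $\SL_2(\FF_q)$ for each large prime $q$. We take such a prime with $q\equiv 1\bmod m$, suitable for both values of $i$, and we set $N=N_0q$.

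The cover $\Sigma_N\to\Sigma_{N_0}$ is then regular with group $\SL_2(\FF_q)$, and each component of $\Sigma_{N_0}\setminus M_{N_0}$ has connected preimage. Each component of $M_{N_0}$ has at least two lifts, as $\SL_2(\FF_q)$ is not cyclic, and exactly one of them belongs to $M_N$. The other lifts connect the preimages of the components together, so $\Sigma_N\setminus M_N$ is connected. The first homology groups of $M_N$ and of the union of the two flowers both have rank $2r$, and they have the same image in $H_1(\Sigma_N)$. Lemma~\ref{lemma:homology} thus shows that $(\bu,\bv)$ is standard, which proves (ii).

Finally, $\chi(\Sigma_N)=q(q^2-1)\chi(\Sigma_{N_0})$. This number is divisible by $2m$, and $q$ can be arbitrarily large.
\end{proof}

\section{Centralizers of finite index subgroups}\label{section:centralizers}

In this section $S=S(N)$ is as in Theorem~\ref{theorem:arithmetic}. For $i\in\{1,2\}$, we consider a surface group $A_i$ containing $S_i$ as a subgroup of finite index $d_i\geq 8$, and we make three assumptions.
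\begin{enumerate}[(H1)]
\item The permutation group induced by $A_i$ on $A_i/S_i$ contains $\Alt(d_i)$.
\item The elements of $S_i$ that fix all neighbors of $o_i$ normally generate $A_i$.
\item If a homomorphism defined on $A_i\ast_{S_i}S$ maps $A_i$ to a finite group, then it is trivial on $A_i$.
\end{enumerate}
We put $\Gamma=A_1\ast_{S_1}S\ast_{S_2}A_2$. Since $S=S_1\ast_C S_2$, we also have $\Gamma=A_1\ast_C A_2$. In particular, $C$ is commensurated in $\Gamma$.

Our goal is Proposition~\ref{proposition:centralizer}. As in \cite{JXY}, we attach finite simple groups to the two ends of each edge of a Bass--Serre tree, we use primitivity to show that the groups attached to two adjacent edges are independent, and we deduce that stabilizers of paths keep decreasing. Arguments of this type originate in \cite[\S3.3]{BM1}.

\subsection{Local actions}

Let $Y$ be the Bass--Serre tree of the splitting $A_1\ast_{S_1}S\ast_{S_2}A_2$. A vertex is \textbf{inner} if its stabilizer is conjugate to $S$, and \textbf{outer} otherwise. Each edge joins an inner vertex to an outer one. All edge stabilizers are commensurable with $C$, so each of them has finite orbits on the edges of $Y$. The edges at the vertex $S$ correspond to $S/S_1\sqcup S/S_2$, that is, to the vertices of $T$. We transport this identification to the other inner vertices.

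Given an edge $e$ and an endpoint $v$ of $e$, we define an action $\rho_{v,e}$ of $\Gamma_e$ as follows. If $v$ is outer, it is the action on the other edges at $v$. If $v$ is inner, it is the action on the $p+1$ edges at $v$ that are neighbors of $e$ in $T$. By (H1), the image of $\rho_{v,e}$ is $\Alt(d_i-1)$ or $\Sym(d_i-1)$ in the first case. It is $\PSL_2(\FF_5)$ in the second case. In both cases the image has a non-abelian simple subgroup $F_{v,e}$ of index at most $2$, with trivial centralizer. As $d_i\geq 8$, the simple groups at the two ends of an edge are not isomorphic.

We write $K_{v,e}$ for the kernel of $\rho_{v,e}$, so that $\gamma K_{v,e}\gamma^{-1}=K_{\gamma v,\gamma e}$ for all $\gamma\in\Gamma$. We call a subgroup $M\leq\Gamma_e$ \textbf{large at $(v,e)$} if $\rho_{v,e}(M)\geq F_{v,e}$. The following facts are immediate.
\begin{enumerate}[(a)]
\item A subgroup of $\Gamma_e$ that is normalized by a large subgroup is either large or contained in $K_{v,e}$.
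\item The commutator of two large subgroups is large.
\item A subgroup that is large at $(v,e)$ fixes no edge at $v$ other than $e$.
\item The group $K_{v,e}$ acts as a finite $p$-group on each of its orbits of edges at $v$.
\end{enumerate}
In (c) and (d) we use the description of the action of $S_i$ on $T$ given after Theorem~\ref{theorem:arithmetic}.

We say that an edge is \textbf{behind} $(v,e)$ if it lies in the same component of $Y\setminus\{v\}$ as $e$. Distances between edges are measured between midpoints. For $n\geq 0$, consider the following statement.
\begin{quote}
$(P_n)$\quad For each pair $(v,e)$ and each finite set $E$ of edges behind $(v,e)$ at distance at most $n$ from $e$, some normal subgroup of $\Gamma_e$ fixes $E$ pointwise and is large at $(v,e)$.
\end{quote}

\begin{lemma}\label{lemma:P1}
The statement $(P_1)$ holds, and hence so does $(P_0)$.
\end{lemma}

\begin{proof}
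Let $u$ be the other endpoint of $e$. The simple group $F_{v,e}$ is not a composition factor of $\Gamma_e/K_{u,e}$, so $K_{u,e}$ is not contained in $K_{v,e}$. By (a), it is large at $(v,e)$. Let $M$ be the kernel of the action of $K_{u,e}$ on the finite set $\Gamma_eE$, which consists of edges at $u$. This is a normal subgroup of $\Gamma_e$, and $K_{u,e}/M$ is a $p$-group by (d). Hence $M$ is not contained in $K_{v,e}$, and it is large by (a).
\end{proof}

\subsection{Independence for two adjacent edges}

\begin{lemma}\label{lemma:independence}
Let $f$ and $f'$ be distinct edges at a vertex $w$, in the same $\Gamma_w$-orbit. Let $u$ and $u'$ be their other endpoints. Then $\Gamma_f\cap K_{u',f'}$ is large at $(u,f)$.
\end{lemma}

\begin{proof}
For an edge $h$ of the orbit $\Gamma_wf$, write $K_h$ for $K_{x,h}$, where $x\neq w$ is the other endpoint of $h$. Write also $\rho=\rho_{u,f}$ and $F=F_{u,f}$. We say that two edges $h,h'\in\Gamma_wf$ are \textbf{linked} if $K_h\cap J=K_{h'}\cap J$, where $J$ is the pointwise stabilizer of some finite set of edges at $w$ containing $h$ and $h'$. This is a $\Gamma_w$-invariant equivalence relation.

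Suppose that the conclusion fails, and put $J=\Gamma_f\cap\Gamma_{f'}$. By $(P_1)$, the group $J$ is large at $(u,f)$ and at $(u',f')$. By (a), we have $J\cap K_{f'}\leq K_f$. So $\rho(J)$ is a quotient of $\rho_{u',f'}(J)$. The proper quotients of the latter group have order at most $2$, and thus $J\cap K_{f'}=J\cap K_f$. In other words, $f$ and $f'$ are linked.

The action of $\Gamma_w$ on $\Gamma_wf$ is primitive. If $w$ is outer, this follows from (H1). If $w$ is inner, it is the action of $S$ on the vertices of $T$ of a given type. Vertex stabilizers in $S$ are transitive on spheres, so a non-trivial invariant equivalence relation identifies two vertices at distance $2$. It then identifies all such pairs and has a single class. We conclude that all edges of $\Gamma_wf$ are linked.

Let $\gamma\in\Gamma_w$. As $f$ and $\gamma^{-1}f$ are linked, there is a finite set of edges at $w$ on whose pointwise stabilizer $J_\gamma$ the homomorphisms $x\mapsto\rho(x)$ and $x\mapsto\rho(\gamma x\gamma^{-1})$ are defined and have the same kernel. Their images contain $F$, by $(P_1)$. Hence there is a unique $\theta(\gamma)\in\Aut(F)$ such that
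$$\rho(\gamma x\gamma^{-1})=\theta(\gamma)(\rho(x))\quad\text{for all $x\in J_\gamma$ with $\rho(x)\in F$}.$$
Again by $(P_1)$, this automorphism does not change when the finite set is enlarged. It follows that $\theta\colon\Gamma_w\to\Aut(F)$ is a homomorphism. For $\gamma\in\Gamma_f$, the automorphism $\theta(\gamma)$ is the conjugation by $\rho(\gamma)$. So $\theta$ extends $\rho$, once the image of $\rho$ is viewed inside $\Aut(F)$.

After conjugating, we may assume that $\Gamma_f=S_i$ and that $\Gamma_w$ is $A_i$ or $S$.
\begin{itemize}
\item If $\Gamma_w=A_i$, then $\rho$ is the action of $S_i$ on the neighbors of $o_i$. By (H2), its kernel normally generates $A_i$. So $\theta$ is trivial, which is absurd.
\item If $\Gamma_w=S$, then $\rho$ is the action of $S_i$ on the non-trivial cosets in $A_i/S_i$. As $d_i-1\geq 7$, we have $\Aut(F)=\Sym(d_i-1)\leq\Sym(d_i)$. The map $\theta$ and the action of $A_i$ on $A_i/S_i$ agree on $S_i$. They thus define a homomorphism $A_i\ast_{S_i}S\to\Sym(d_i)$ that is non-trivial on $A_i$, contradicting (H3).\qedhere
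\end{itemize}
\end{proof}

\subsection{Stabilizers of paths}

\begin{proposition}\label{proposition:Pn}
The statement $(P_n)$ holds for all $n\geq 0$.
\end{proposition}

\begin{proof}
Let $n\geq 1$ and assume $(P_n)$, which implies $(P_{n-1})$. Consider a pair $(v,e)$ and a finite set $E$ as in $(P_{n+1})$. We may enlarge $E$ so that it is $\Gamma_e$-invariant and contains the geodesic from $e$ to each of its edges. Let $E'$ be the set of edges of $E$ at distance at most $n$ from $e$. Let $M$ and $M'$ be the pointwise stabilizers of $E$ and $E'$ in $\Gamma_e$. Both are normal in $\Gamma_e$, and $M'$ is large at $(v,e)$ by $(P_n)$. Suppose for a contradiction that $M$ is not large, so that $M\leq K_{v,e}$ by (a).

For each $f\in E$ at distance exactly $n$ from $e$, let $u_f$ be the endpoint of $f$ that is further from $e$, and put $M_f=M'\cap K_{u_f,f}$. Each $M_f$ is normal in $M'$. By (d), the intersection of the groups $M_f$ acts on $E$ as a $p$-group. Its image under $\rho_{v,e}$ is thus a $p$-group, so this intersection is not large at $(v,e)$. But it contains an iterated commutator of all the groups $M_f$. By (b), one of these groups is not large, and by (a) we get an edge $f$ such that
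$$M_f\leq K_{v,e}.$$

Let $f_0$ be the edge preceding $f$ on the geodesic from $e$ to $f$, and let $w$ be the common endpoint of $f_0$ and $f$. By $(P_{n-1})$, the group $\Gamma_e\cap\Gamma_{f_0}$ is large at $(w,f_0)$. By (c), it contains an element $\gamma$ with $f'=\gamma f\neq f$. Since $\gamma$ normalizes $M'$ and $K_{v,e}$, we also have
$$M_{f'}=\gamma M_f\gamma^{-1}\leq K_{v,e}.$$

Write $u=u_f$ and $u'=u_{f'}$. The edges $e$ and $f'$ are behind $(u,f)$, at distances $n$ and $1$ from $f$. By $(P_n)$, there is a normal subgroup $L_1$ of $\Gamma_f$ that fixes $e$ and $f'$ and is large at $(u,f)$. By Lemma~\ref{lemma:independence}, the group $L_2=\Gamma_f\cap K_{u',f'}$ is large at $(u,f)$ as well. The groups $L_1$ and $L_2$ normalize each other, so $L=L_1\cap L_2$ is large at $(u,f)$ by (b).

The group $L$ fixes $e$ and hence normalizes $M'$. Moreover, $M'$ is not contained in $K_{u,f}$, since otherwise $M'=M_f\leq K_{v,e}$. So $M'$ is large at $(u,f)$ by (a), and $R=[L,M']$ is large at $(u,f)$ by (b). On the other hand, $L$ lies in $K_{u',f'}$, which is normalized by $M'$. This gives
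$$R\leq M'\cap K_{u',f'}=M_{f'}\leq K_{v,e}.$$
Thus $M'\cap K_{v,e}$ contains the kernel $M_f$ of $\rho_{u,f}|_{M'}$ and a subgroup that is large at $(u,f)$. It therefore has index at most $2$ in $M'$. This contradicts the fact that $M'$ is large at $(v,e)$.
\end{proof}

\begin{proposition}\label{proposition:centralizer}
No non-trivial element of $\Gamma$ centralizes a finite index subgroup of $C$.
\end{proposition}

\begin{proof}
Suppose that $\gamma$ centralizes a finite index subgroup of $C$. It then centralizes a finite index subgroup of each edge stabilizer. Each vertex stabilizer embeds in $\PSL_2(\RR)$ in such a way that the adjacent edge stabilizers are lattices. Lattices have trivial centralizer, so $\gamma=1$ if $\gamma$ fixes a vertex of $Y$.

Otherwise $\gamma$ is hyperbolic. Let $e_0,e_1,e_2,\ldots$ be consecutive edges of its axis, and let $J\leq\Gamma_{e_0}$ be a finite index subgroup commuting with $\gamma$. The group $J$ fixes $\gamma^ke_0$ for all $k\in\ZZ$, and hence the whole axis. By Proposition~\ref{proposition:Pn} and (c), the pointwise stabilizer of $\{e_0,\ldots,e_n\}$ does not fix $e_{n+1}$. These stabilizers thus form an infinite strictly decreasing chain between $\Gamma_{e_0}$ and $J$, which is impossible.
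\end{proof}

\section{Simple amalgams}\label{section:simple}

\begin{theorem}\label{theorem:criterion}
Under the assumptions \textup{(H1)}, \textup{(H2)} and \textup{(H3)}, the group $\Gamma=A_1\ast_C A_2$ of \S\ref{section:centralizers} is simple.
\end{theorem}

\begin{proof}
Let $M$ be a normal subgroup of $\Gamma$ containing an element $\gamma\neq 1$. We first argue as in \cite[Appendix~A]{Radu}. For $x$ in the finite index subgroup $C\cap\gamma^{-1}C\gamma$ of $C$, the commutator $\gamma x\gamma^{-1}x^{-1}$ belongs to $M\cap C$. By Proposition~\ref{proposition:centralizer}, one of these commutators is non-trivial.

Hence $M\cap S$ has finite index in $S$, by Theorem~\ref{theorem:arithmetic}(ii). The images of $A_1$ and $A_2$ in $\Gamma/M$ are therefore finite, and by (H3) they are trivial. As $A_1$ and $A_2$ generate $\Gamma$, we get $M=\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:simple}]
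Put $A_i=\Pi_{g_i}$, $n=2\max(g_1,g_2)+1$ and $r=3n+2$. Let $\bx_i$ and $\by_i$ be the $r$-tuples in $A_i$ given by Lemma~\ref{lemma:tuples}. We apply Proposition~\ref{proposition:arithmetic} with this value of $r$ and with $m=(g_1-1)(g_2-1)$. It provides a lattice $S=S_1\ast_C S_2$ and a standard pair $(\bu_i,\bv_i)$ in each $S_i$.

The number $d_i=\chi(S_i)/\chi(A_i)$ is an integer. The tuples $\bx_i$ and $\by_i$ were fixed before $S$, so we may assume that $d_i\geq 8$ and that $d_i$ is large enough for Proposition~\ref{proposition:covers}. Let $D_i\leq A_i$ be the resulting subgroup of index $d_i$. It has the same genus as $S_i$. By Lemma~\ref{lemma:unique}, we can identify $S_i$ with $D_i$ so that $\bu_i$ is conjugate to $\bx_i$ and $\bv_i$ is conjugate to $\by_i$ in $A_i$.

Assumption (H1) is now Proposition~\ref{proposition:covers}(i). Assumption (H2) follows from Proposition~\ref{proposition:arithmetic}(iii) and Lemma~\ref{lemma:tuples}(ii). Since $\bu_i$ and $\bv_i$ are conjugate in $S$, the tuples $\bx_i$ and $\by_i$ are conjugate in $A_i\ast_{S_i}S$, and (H3) follows from Lemma~\ref{lemma:tuples}(iii). By Theorem~\ref{theorem:criterion}, the group $\Gamma=A_1\ast_C A_2$ is simple.

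Finally, $\chi(\Gamma)=\chi(A_1)+\chi(A_2)-6\chi(S_1)$ is unbounded as $S$ varies. We thus obtain infinitely many isomorphism classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:circle}]
Let $\Gamma$ be one of the groups just constructed, with $A_1=\Pi_g$. It commensurates $A_1$. Gluing the mapping cylinders of the two coverings gives a finite $3$-dimensional classifying space for $\Gamma$. The subgroup $S$ acts freely and cocompactly on the contractible complex $\HH\times T$, which has non-zero compactly supported cohomology in degree $3$. So $S$ and $\Gamma$ have cohomological dimension $3$.

An isomorphism between finite index subgroups of $A_1$ induces a unique equivariant homeomorphism of $\partial\HH$. The action of $A_1$ on $\partial\HH$ therefore extends to $\Gamma$, and this action is faithful because $\Gamma$ is simple.

Suppose that $\gamma\in\Gamma$ fixes an open arc $I$ pointwise. Choose a non-trivial element $x\in A_1\cap\gamma^{-1}A_1\gamma$ whose two fixed points lie in $I$. The elements $x$ and $\gamma x\gamma^{-1}$ of $A_1$ agree near these points, so they are equal. Thus $\gamma$ fixes $\bigcup_{k\in\ZZ}x^k(I)=\partial\HH$ pointwise, and $\gamma=1$.
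\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:lattices}]
If $G\cong\PSL_2(\RR)$, then $\Lambda$ is a surface group and Theorem~\ref{main:simple} applies. Otherwise, let $\Gamma$ be an amalgam of two copies of $\Lambda$ over a subgroup of finite index. It is infinite and finitely generated, and it commensurates the first copy of $\Lambda$. By Mostow rigidity \cite{Mostow}, each isomorphism between finite index subgroups of $\Lambda$ extends to a unique automorphism of $G$. This gives a homomorphism from $\Gamma$ to the linear group $\Aut(G)$, which is injective on $\Lambda$. Its image is residually finite by Malcev's theorem, so $\Gamma$ is not simple.
\end{proof}

\phantomsection
\addcontentsline{toc}{section}{References}

\begin{thebibliography}{MVW84}

\bibitem[AL26]{AL} M.~Amir and N.~Lazarovich, \emph{Simple lattices in products of Davis complexes}, arXiv:2605.09493.

\bibitem[B+25]{BELRVW} Y.~Barnea, M.~Ershov, A.~Le~Boudec, C.~D.~Reid, M.~Vannacci and Th.~Weigel, \emph{On commensurators of free groups and free pro-$p$ groups}, arXiv:2507.04120.

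\bibitem[Bha94]{Bhattacharjee} M.~Bhattacharjee, \emph{Constructing finitely presented infinite nearly simple groups}, Comm. Algebra \textbf{22} (1994), 4561--4589.

\bibitem[BM00a]{BM1} M.~Burger and S.~Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. IH\'ES \textbf{92} (2000), 113--150.

\bibitem[BM00b]{BM2} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000), 151--194.

\bibitem[BN74]{BN} A.~Blass and P.~M.~Neumann, \emph{An application of universal algebra in group theory}, Michigan Math. J. \textbf{21} (1974), 167--169.

\bibitem[Che51]{Chevalley} C.~Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan \textbf{3} (1951), 36--44.

\bibitem[JXY26]{JXY} W.~Ji, Z.~Xie and J.~Yang, \emph{A finitely presented simple group of cohomological dimension three}, arXiv:2612.22552.

\bibitem[LN91]{LN} D.~D.~Long and G.~A.~Niblo, \emph{Subgroup separability and $3$-manifold groups}, Math. Z. \textbf{207} (1991), 209--215.

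\bibitem[Mar91]{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mil76]{Millson} J.~J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

\bibitem[Mos73]{Mostow} G.~D.~Mostow, \emph{Strong rigidity of locally symmetric spaces}, Annals of Mathematics Studies 78, Princeton University Press, 1973.

\bibitem[MVW84]{MVW} C.~R.~Matthews, L.~N.~Vaserstein and B.~Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. \textbf{48} (1984), 514--532.

\bibitem[Neu73]{Neumann} P.~M.~Neumann, \emph{The SQ-universality of some finitely presented groups}, J. Austral. Math. Soc. \textbf{16} (1973), 1--6.

\bibitem[Rad20]{Radu} N.~Radu, \emph{New simple lattices in products of trees and their projections}, with an appendix by P.-E.~Caprace, Canad. J. Math. \textbf{72} (2020), 1624--1690.

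\bibitem[Rat07]{Rattaggi} D.~Rattaggi, \emph{A finitely presented torsion-free simple group}, J. Group Theory \textbf{10} (2007), 363--371.

\bibitem[Sco78]{Scott} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978), 555--565; correction, ibid. \textbf{32} (1985), 217--220.

\bibitem[Ser80]{Serre} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem[Vig80]{Vigneras} M.-F.~Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Mathematics 800, Springer, 1980.

\bibitem[Wil08]{Wilton} H.~Wilton, \emph{Hall's theorem for limit groups}, Geom. Funct. Anal. \textbf{18} (2008), 271--303.

\bibitem[Wil12]{WiltonAlt} H.~Wilton, \emph{Alternating quotients of free groups}, Enseign. Math. \textbf{58} (2012), 49--60.

\bibitem[Wis07]{Wise} D.~T.~Wise, \emph{Complete square complexes}, Comment. Math. Helv. \textbf{82} (2007), 683--724.

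\end{thebibliography}

\end{document}
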